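# Nonnegative curvature does not give a √log n embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andoni, Naor and Neiman asked whether, for $1<p\le 2$, every $n$-point metric space embeds into the Wasserstein space $\mathcal P_p(\mathbb R^3)$ with distortion $O_p((\log n)^{1-1/p})$. We show that the answer is no for every such $p$. We construct explicit $n$-point spaces that need distortion $\Omega((\log n/\log\log n)^{3/4})$ in every Alexandrov space of nonnegative curvature. This includes the classical and the adapted $2$-Wasserstein spaces. For every $1<p<\infty$ we also obtain a lower bound for $\mathcal P_p(\ell_2)$ with exponent strictly larger than $1/2$.

## 1. Introduction

For metric spaces $(X,d)$ and $(M,\rho)$, the distortion $c_M(X,d)$ is the infimum of those $\Delta$ for which there are $F:X\to M$ and $\sigma>0$ with
$$\sigma\, d(z,z')/\Delta\le \rho(F(z),F(z'))\le \sigma\, d(z,z')\qquad(z,z'\in X).$$
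We write $\mathcal P_p(H)$ for the $p$-Wasserstein space over a separable Hilbert space $H$, and $W_p$ for its metric. Alexandrov spaces are complete and geodesic, and may be infinite-dimensional. For a random variable $U$, put $\|U\|_p=(\mathbb E|U|^p)^{1/p}$.

### The problem and previous results

Bourgain [Bo] proved that every $n$-point metric space embeds into Hilbert space with distortion $O(\log n)$. Nonnegatively curved spaces can be much better hosts. Andoni, Naor and Neiman [ANN, Theorem 1] proved that every finite metric space satisfies
$$c_{\mathcal P_p(\mathbb R^3)}(X,d^{1/p})=1\qquad(1<p<\infty). \tag{1}$$
So expanders, which are extremal for Bourgain's theorem, embed into the nonnegatively curved space $\mathcal P_2(\mathbb R^3)$ with distortion $O(\sqrt{\log n})$.

**Question** ([ANN], subsection "Towards the metric cotype dichotomy problem"). For $1<p\le2$, does every $n$-point metric space satisfy $c_{\mathcal P_p(\mathbb R^3)}(X,d)\lesssim_p(\log n)^{1-1/p}$?

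They call this "an especially intriguing challenge in embedding theory". A positive answer would have resolved the metric cotype dichotomy problem of Mendel and Naor [MN1]. They also leave open the version for snowflakes $(X,d^\alpha)$ with $1/p<\alpha<1$, where the proposed bound is $(\log n)^{\alpha-1/p}$.

To our knowledge, the best previous lower bounds for the worst $n$-point space are as follows.

- For nonnegatively curved targets the bound is $\sqrt{\log n}$. It follows from Ohta's theorem [O] that these spaces have Markov type 2 in the sense of Ball [Ba].
- For $\alpha$-snowflakes in $\mathcal P_p(\mathbb R^3)$ the bound is $(\log n)^{\alpha-1/p}$ when $p\le2$ [ANN, Theorem 2]. It is $(\log n)^{\alpha-1/2}$ when $p>2$, by Zolotov's Markov type estimates [Z].
- For $1<p<2$ and $\alpha=1$, one can also extract the bound $\sqrt{\log n}$ from Markov convexity, which passes to Lipschitz quotients [MN2]. The essential case of the Question is therefore $p=2$.

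Sun and Zhang [SZ] recently found the optimal scale in the metric cotype inequality for nonnegative curvature, answering a question from [EMN]. Applied directly to discrete tori, their inequality gives $\sqrt{\log n/\log\log n}$. None of these bounds exceeds $\sqrt{\log n}$.

### New results

**Theorem 1.** There is a universal $c>0$ with the following property. For $1/2<\alpha\le1$ and all large $n$, there is an $n$-point metric space $(X,d)$ such that every Alexandrov space $M$ of nonnegative curvature satisfies
$$c_M(X,d^\alpha)\ge c\Big(\frac{\log n}{\log\log n}\Big)^{\alpha-\frac1{4\alpha}}.$$
For $\alpha=1$ this reads $c_M(X,d)\ge c\,(\log n/\log\log n)^{3/4}$.

The theorem applies to $\mathcal P_2(\mathbb R^3)$. By [ABGHP, Theorems 1.4 and 2.2], it also applies to the adapted Bures–Wasserstein space and to the adapted Wasserstein space of all stochastic processes, uniformly in the dimension and the time horizon.

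**Theorem 2.** Let $1<p<\infty$, $s=\min(p,2)$, $q=\max(p,2)$ and $1/s<\alpha\le1$. For all large $n$ there is an $n$-point metric space $(X,d)$ such that, for every separable Hilbert space $H$,
$$c_{\mathcal P_p(H)}(X,d^\alpha)\gtrsim_p\Big(\frac{\log n}{\log\log n}\Big)^{\beta},\qquad \beta=\Big(\alpha-\frac1s\Big)\Big(1+\frac1{\alpha q(s-1)}\Big).$$
For $\alpha=1$, the exponent is $\beta=1-\frac1{2p}$ if $p\le2$, and $\beta=\frac12+\frac1{2p}$ if $p\ge2$.

Since $\beta>\alpha-1/s$, **the Question and its snowflake version have negative answers for all $1<p\le2$ and $1/p<\alpha\le1$.**

### Method

Acciaio, Bartl, Grass, Hou and Pammer [ABGHP] write a transport distance as the minimum of a flat distance over representatives, as in their Procrustes formula
$$d_{\rm ABW}(L,L')=\min_{O\in\mathbf O}\|L-L'O\|_{\rm F}. \tag{2}$$
Here $\mathbf O$ is a group of block-diagonal orthogonal matrices. Once one representative is fixed, all others can be aligned optimally with it. Flat identities then become one-sided metric inequalities. The Lang–Schroeder–Sturm inequality in Section 4 and the lifts of Markov chains in Section 5 resemble this alignment.

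We use two inequalities, one for discrete tori and one for random walks. For $p=2$, each alone yields distortion about $\sqrt{\log n}$. The main new ingredient is a space on which the two losses multiply while the logarithms of the sizes add.

For $p=2$ and $\alpha=1$, the space is built from the torus $\mathbb Z_{2m}^m$ and a group with no relation of length at most $3m$. At cost $\sqrt m$, a path may write the current value of one torus coordinate into the group. A word recording about $\sqrt m$ half-turns forces those half-turns to be made one after another. This produces distances of order $m^{3/2}$ with only $e^{O(m\log m)}$ points. Any $1$-Lipschitz map into nonnegative curvature shrinks these distances to $O(m^{3/4})$ on average.

## 2. The spaces

Fix integers $K,m\ge2$ and $R\ge1$, and a real number $\tau$, such that
$$1\le\tau\le m,\qquad N:=Rm\le K\tau. \tag{3}$$
In particular $R\le K$.

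**Lemma 3.** There is a finite group $G$ with $\log|G|\lesssim K\log(mK)$, containing elements $a_{i,t}$ for $1\le i\le K$ and $t\in\mathbb Z_{2m}$, such that no nonempty reduced word of length at most $3K$ in the letters $a_{i,t}^{\pm1}$ equals the identity.

*Proof.* We use Margulis's argument [Ma]. By Sanov's theorem [Sa], the matrices
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a free group. Put $J=2mK$. Then the conjugates $A^jBA^{-j}$, $1\le j\le J$, freely generate a subgroup. They and their inverses have $\ell_\infty$ operator norm at most $3(1+2J)^2\le27J^2$.

Let $Q=(27J^2)^{3K}+2$. A nonempty reduced word of length at most $3K$ in these conjugates is an integer matrix $W\ne I$ whose entries have absolute value at most $Q-2$. Hence $W\not\equiv I\pmod Q$. Take $G=SL_2(\mathbb Z/Q\mathbb Z)$, and let the $a_{i,t}$ be the reductions of the $J$ conjugates. Then $|G|\le Q^4$. ∎

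Let $X=\mathbb Z_{2m}^K\times G$, with two kinds of undirected edges:

- A **torus edge** of length $1$ joins $(x,g)$ to $(x+\varepsilon,g)$, for each $\varepsilon\in\{-1,1\}^K$.
- A **letter edge** of length $\tau$ joins $(x,g)$ to $(x,g\,a_{i,x_i})$, for each $1\le i\le K$.

Let $d$ be the minimum of $N$ and the shortest-path distance, the latter being infinite if there is no path. Then $d$ is a metric whose nonzero values lie in $[1,N]$, and
$$\log|X|\lesssim K\log(mK). \tag{4}$$

Define $T_i:X\to X$ by
$$T_i(x,g)=\big(x+me_i,\ g\,a_{i,x_i}\,a_{i,x_i+m}^{-1}\big).$$
Since $x_i+2m=x_i$, each $T_i$ is an involution.

**Lemma 4.** If $i_j\ne i_{j+1}$ for $1\le j<R$, then $d(z,T_{i_R}\cdots T_{i_1}z)=N$ for every $z\in X$.

*Proof.* Write $z=(x,g)$. The group coordinate of $T_{i_R}\cdots T_{i_1}z$ is $gw$, where
$$w=a_{i_1,t_1}a_{i_1,t_1+m}^{-1}\cdots a_{i_R,t_R}a_{i_R,t_R+m}^{-1}$$
for some $t_1,\dots,t_R\in\mathbb Z_{2m}$. This word is reduced, because $t_j\ne t_j+m$ and $i_j\ne i_{j+1}$.

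Suppose a path of length less than $N$ joins the two points. By (3), it has fewer than $N/\tau\le K$ letter edges. Traversing a letter edge at torus position $y$ multiplies the group coordinate on the right by some $a_{i,y_i}^{\pm1}$. Let $u$ be the word formed by these letters, in order.

Then $uw^{-1}$ is the identity in $G$ and has length at most $K+2R\le3K$. By Lemma 3, the free reduction of $u$ is $w$. Free reduction only deletes letters, so $w$ occurs as a subsequence of $u$. Fix such an occurrence.

For each $j$, consider the part of the path between the edges carrying the $(2j-1)$st and the $(2j)$th letters of this occurrence. Coordinate $i_j$ equals $t_j$ at the start of this part and $t_j+m$ at its end. A torus edge changes that coordinate by $\pm1$, and a letter edge does not change it. So this part contains at least $m$ torus edges.

The $R$ parts occupy disjoint time intervals. The path therefore has length at least $Rm=N$, a contradiction. ∎

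## 3. The obstruction

Let $(M,\rho)$ be a metric space. Fix $p\ge1$, $s>1$, $\kappa\ge1-1/s$ and $C\ge1$. Consider the following two properties, which are versions of Markov type [Ba] and metric cotype [MN1].

**(M)** Let $(Z_t)$ be a Markov chain on a finite set $V$, with symmetric transition matrix and uniform initial distribution. For every $f:V\to M$ and every $R\in\{1,2,4,\dots\}$,
$$\|\rho(f(Z_R),f(Z_0))\|_p\le CR^{1/s}\,\|\rho(f(Z_1),f(Z_0))\|_p.$$

**(T)** Let $m\in\{2,4,8,\dots\}$ and $K=\lceil m^\kappa\rceil$. Suppose $f:\mathbb Z_{2m}^K\to M$ satisfies $\rho(f(x+\varepsilon),f(x))\le\lambda$ for all $x$ and all $\varepsilon\in\{-1,1\}^K$. Then, for independent uniform $x$ and $i$,
$$\|\rho(f(x+me_i),f(x))\|_p\le Cm^{1/s}\lambda.$$

**Proposition 5.** Let $1/s<\alpha\le1$. For all large $n$ there is an $n$-point metric space $(X,d)$, depending only on $n,s,\kappa,\alpha$, such that every $M$ satisfying (M) and (T) has
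$$c_M(X,d^\alpha)\gtrsim_{C,\kappa}\Big(\frac{\log n}{\log\log n}\Big)^{(\alpha-\frac1s)(1+\frac1{\alpha s\kappa})}.$$

*Proof.* **Parameters.** Let $m\ge2$ be a power of two. Put $K=\lceil m^\kappa\rceil\ge2$ and $\tau=m^{1/(\alpha s)}\in[1,m]$. Since $K\ge m^{1-1/s}$ and $\tau\ge m^{1/s}$, we have $K\tau/m\ge1$. Let $R$ be the largest power of two not exceeding $K\tau/m$. Then (3) holds, and
$$N=Rm\ge\tfrac12K\tau\ge\tfrac12\,(m^\kappa)^{1+\frac1{\alpha s\kappa}}. \tag{5}$$

Let $(X,d)$ be the space of Section 2. Take $Z_0$ uniform in $X$ and indices $i_1,i_2,\dots$ uniform in $\{1,\dots,K\}$, all independent. Set $Z_j=T_{i_j}Z_{j-1}$. This chain has a symmetric transition matrix, because the $T_i$ are involutions.

**Upper bound.** Let $F:X\to M$. Let $\lambda_{\rm tor}$ and $\lambda_{\rm let}$ be the largest values of $\rho(F(z),F(z'))$ over torus edges and over letter edges, respectively.

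Write $Z_0=(x,g)$, $i=i_1$ and $g'=ga_{i,x_i}$. Split the first step as
$$(x,g)\ \to\ (x,g')\ \to\ (x+me_i,g')\ \to\ (x+me_i,\ g'a_{i,x_i+m}^{-1})=Z_1.$$
The first and third moves are letter edges. The variables $x,i,g'$ are independent and uniform, so we may condition on $g'$ and apply (T) to $F(\cdot,g')$. This gives
$$\|\rho(F(Z_1),F(Z_0))\|_p\le Cm^{1/s}\lambda_{\rm tor}+2\lambda_{\rm let}.$$
By (M),
$$\|\rho(F(Z_R),F(Z_0))\|_p\le CR^{1/s}\big(Cm^{1/s}\lambda_{\rm tor}+2\lambda_{\rm let}\big). \tag{6}$$

Now suppose that $\sigma d(z,z')^\alpha/\Delta\le\rho(F(z),F(z'))\le\sigma d(z,z')^\alpha$ for all $z,z'$. Then $\lambda_{\rm tor}\le\sigma$ and $\lambda_{\rm let}\le\sigma\tau^\alpha=\sigma m^{1/s}$. So the right side of (6) is at most $C(C+2)\sigma N^{1/s}$.

**Lower bound.** Since $R\le K$, the hypothesis of Lemma 4 holds with probability
$$(1-1/K)^{R-1}\ge(1-1/K)^{K-1}\ge1/e.$$
So the left side of (6) is at least $\sigma N^\alpha/(e\Delta)$. Hence
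$$c_M(X,d^\alpha)\ge\frac{N^{\alpha-1/s}}{e\,C(C+2)}. \tag{7}$$

**Cardinality.** By (4), there is $C_\kappa\ge1$ with $\log|X|\le C_\kappa m^\kappa\log m$. Given large $n$, choose the largest power of two $m$ with $C_\kappa m^\kappa\log m\le\log n$. Then $\log m\lesssim_\kappa\log\log n$, and maximality gives
$$m^\kappa\gtrsim_\kappa\frac{\log n}{\log\log n}.$$
Add points at distance $N$ from all other points until there are exactly $n$. This cannot decrease the distortion. Now (5) and (7) give the claim. ∎

## 4. Nonnegative curvature: proof of Theorem 1

Let $M$ be an Alexandrov space of nonnegative curvature. The Lang–Schroeder–Sturm inequality [LS, St] states that
$$\mathbb E\rho(Y,Y')^2\le2\,\mathbb E\rho(Y,o)^2 \tag{8}$$
for every $o\in M$ and all independent, identically distributed, finitely supported $M$-valued random variables $Y,Y'$.

For a distance of the form (2), this is precisely the alignment argument. Fix a representative $L$ of $o$. For each value of $Y$, choose a representative nearest to $L$. The resulting independent random matrices $U,U'$ satisfy
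$$\mathbb E\rho(Y,Y')^2\le\mathbb E\|U-U'\|_{\rm F}^2=2\,\mathbb E\|U-L\|_{\rm F}^2-2\|\mathbb EU-L\|_{\rm F}^2\le2\,\mathbb E\rho(Y,o)^2.$$

We now deduce (M) and (T) from (8), with $p=s=2$, $\kappa=1$ and $C=\sqrt e$. These two deductions are known. The first is Ohta's dyadic argument [O], and the second is due to Sun and Zhang [SZ]. We include both for completeness.

**Property (M).** The transition matrix is symmetric, so conditionally on $Z_t$ the states $Z_0$ and $Z_{2t}$ are independent and identically distributed. Applying (8) with $o=f(Z_t)$ and averaging gives
$$\mathbb E\rho(f(Z_{2t}),f(Z_0))^2\le2\,\mathbb E\rho(f(Z_t),f(Z_0))^2.$$
Iterating proves (M).

**Property (T).** Here $K=m=2^k$. For $0\le j\le k$, let $S_j\subseteq\{1,\dots,m\}$ contain each index independently with probability $2^{-j}$. Let $x$ be uniform in the torus, and let $\varepsilon,\varepsilon'$ be uniform sign vectors. Take all of these independent. Write $\varepsilon_S$ for $\varepsilon$ with its coordinates outside $S$ set to zero, and put
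$$E_j=\mathbb E\rho\big(f(x+2^j\varepsilon_{S_j}),f(x)\big)^2.$$
Then $E_0\le\lambda^2$. For $j<k$, apply (8) conditionally on $x$ and $S_j$ to get
$$\mathbb E\rho\big(f(x+2^j\varepsilon_{S_j}),f(x+2^j\varepsilon'_{S_j})\big)^2\le2E_j. \tag{9}$$

The point $x+2^j\varepsilon'_{S_j}$ is uniform and independent of $(S_j,\varepsilon,\varepsilon')$. The integer vector $2^j(\varepsilon_{S_j}-\varepsilon'_{S_j})$ has independent coordinates. Each coordinate takes each of the values $\pm2^{j+1}$ with probability $2^{-j-2}$, and is zero otherwise. This is the law of $2^{j+1}\varepsilon_{S_{j+1}}$. So the left side of (9) equals $E_{j+1}$, and therefore $E_k\le m\lambda^2$.

The event $|S_k|=1$ has probability $(1-1/m)^{m-1}\ge1/e$. Conditionally on it, $2^k\varepsilon_{S_k}=me_i$ in $\mathbb Z_{2m}^m$, with $i$ uniform. Hence
$$\mathbb E\rho(f(x+me_i),f(x))^2\le em\lambda^2,$$
which is (T).

Proposition 5 now gives the exponent $(\alpha-\frac12)(1+\frac1{2\alpha})=\alpha-\frac1{4\alpha}$. This proves Theorem 1. ∎

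## 5. Wasserstein spaces: proof of Theorem 2

Let $s=\min(p,2)$, $q=\max(p,2)$, $p'=p/(p-1)$ and $B_p=\max(p,p')-1\ge1$. We prove that $\mathcal P_p(H)$ satisfies (M) and (T) with
$$\kappa=q(1-1/s),\qquad C=10B_p.$$
Since $s\kappa=q(s-1)$, Theorem 2 then follows from Proposition 5.

We use Burkholder's inequality [Bu]. It states that $H$-valued martingale differences $\eta_j$ satisfy the first inequality in
$$\Big\|\sum_j\eta_j\Big\|_p\le B_p\Big\|\Big(\sum_j|\eta_j|^2\Big)^{1/2}\Big\|_p\le B_p\Big(\sum_j\|\eta_j\|_p^s\Big)^{1/s}. \tag{10}$$
The second inequality follows from $\|\cdot\|_{\ell_2}\le\|\cdot\|_{\ell_p}$ when $p\le2$, and from Minkowski's inequality when $p\ge2$.

### 5.1 Aligning representatives along a chain

Lifts of reversible chains were used by Zolotov [Z]. The forward–backward martingale decomposition below follows Naor, Peres, Schramm and Sheffield [NPSS]. We need a version for nonreversible chains, with one alignment shared by several chains.

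Let $V$ be finite and let $f(v)=\mu_v\in\mathcal P_p(H)$. Finitely supported measures are dense in $\mathcal P_p(H)$. By continuity, it suffices to prove (M) and (T) when every $\mu_v$ is finitely supported.

For all $u,v\in V$, fix an optimal coupling $\pi_{uv}$ of $\mu_u$ and $\mu_v$, in such a way that $\pi_{vu}(h',h)=\pi_{uv}(h,h')$. On the finite set $\widetilde V=\{(u,h):\mu_u(h)>0\}$, define
$$\nu(u,h)=\frac{\mu_u(h)}{|V|},\qquad b(u,h;v)=\sum_{h'}\frac{\pi_{uv}(h,h')}{\mu_u(h)}\,(h'-h).$$
By Jensen's inequality,
$$\sum_h\mu_u(h)\,|b(u,h;v)|^p\le W_p(\mu_u,\mu_v)^p. \tag{11}$$

**Lemma 6.** Let $(Z_t)$ be a Markov chain on $V$ with doubly stochastic transition matrix $P$ and uniform initial distribution. Put $\delta=\|W_p(\mu_{Z_1},\mu_{Z_0})\|_p$ and
$$\gamma(u,h)=\frac12\sum_v\big(P(u,v)-P(v,u)\big)\,b(u,h;v).$$
Then, for every integer $t\ge1$,
$$\|W_p(\mu_{Z_t},\mu_{Z_0})\|_p\le3B_p\,t^{1/s}\delta+t\,\|\gamma\|_{L_p(\nu)}.$$

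*Proof.* Define the lift of $P$ to $\widetilde V$ by
$$\widetilde P\big((u,h),(v,h')\big)=P(u,v)\,\frac{\pi_{uv}(h,h')}{\mu_u(h)}.$$
The measure $\nu$ is stationary for $\widetilde P$, because $P$ is doubly stochastic. By the symmetry of the couplings, the time reversal of $\widetilde P$ is the lift of $P^\top$.

Let $Y_j=(Z_j,\xi_j)$ be the stationary lifted chain. Its first coordinate has the law of the given chain. Conditionally on $Z_0,\dots,Z_t$, the pair $(\xi_{j-1},\xi_j)$ has law $\pi_{Z_{j-1}Z_j}$, and so $\xi_j$ has law $\mu_{Z_j}$. Therefore
$$\|\xi_j-\xi_{j-1}\|_p=\delta,\qquad \|W_p(\mu_{Z_t},\mu_{Z_0})\|_p\le\|\xi_t-\xi_0\|_p.$$

The forward and backward drifts are
$$D(u,h)=\sum_vP(u,v)\,b(u,h;v),\qquad D^*(u,h)=\sum_vP(v,u)\,b(u,h;v).$$
They are conditional expectations of a single increment, so both have $L_p(\nu)$ norm at most $\delta$. Also $D-D^*=2\gamma$. For $1\le j\le t$, set
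$$\eta_j=\xi_j-\xi_{j-1}-D(Y_{j-1}),\qquad \eta_j^*=\xi_{j-1}-\xi_j-D^*(Y_j).$$
Then $\eta_1,\dots,\eta_t$ are martingale differences for the chain, and $\eta_t^*,\dots,\eta_1^*$ are martingale differences for the reversed chain. Each has $L_p$ norm at most $2\delta$. Summing the definitions gives
$$2(\xi_t-\xi_0)=\sum_{j=1}^t\eta_j-\sum_{j=1}^t\eta_j^*+D(Y_0)-D^*(Y_t)+2\sum_{j=1}^{t-1}\gamma(Y_j).$$
By (10),
$$2\|\xi_t-\xi_0\|_p\le4B_pt^{1/s}\delta+2\delta+2t\|\gamma\|_{L_p(\nu)}.$$
Since $B_p\ge1$, the lemma follows. ∎

If $P$ is symmetric, then $\gamma=0$. This proves (M), with constant $3B_p$.

### 5.2 The torus inequality

Let $V=\mathbb Z_{2m}^K$, with $m$ and $K$ as in (T). Assume that $W_p(\mu_x,\mu_{x+\varepsilon})\le\lambda$ for all $x$ and $\varepsilon$.

**Step 1: a chain for each direction.** For each $i$, consider the doubly stochastic matrix
$$P_i(x,x+\varepsilon)=2^{-K}(1+\varepsilon_i).$$
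Its steps are uniform sign vectors conditioned on $\varepsilon_i=1$. The function $\gamma$ of Lemma 6 for $P_i$ is
$$\gamma_i(x,h)=\mathbb E_\varepsilon\big[\varepsilon_i\,b(x,h;x+\varepsilon)\big].$$
After $m$ steps from a uniform point $x$, the chain is at $x+me_i+\theta$. Here $\theta$ is independent of $x$, its $i$th coordinate is zero, and its other coordinates are independent sums of $m$ independent signs. For fixed $i$, Lemma 6 gives
$$\|W_p(\mu_{x+me_i+\theta},\mu_x)\|_p\le3B_pm^{1/s}\lambda+m\|\gamma_i\|_{L_p(\nu)}.$$

**Step 2: removing $\theta$.** Consider the walk with steps $\varepsilon+\varepsilon'$, where $\varepsilon,\varepsilon'$ are independent uniform sign vectors conditioned on $\varepsilon_i=1$ and $\varepsilon'_i=-1$. Its transition matrix is symmetric, and each step moves the measure by at most $2\lambda$. Its displacement after $m/2$ steps has the law of $\theta$. Start it at the uniform point $x+me_i$. Lemma 6 gives
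$$\|W_p(\mu_{x+me_i+\theta},\mu_{x+me_i})\|_p\le6B_pm^{1/s}\lambda.$$
So for each fixed $i$,
$$\|W_p(\mu_{x+me_i},\mu_x)\|_p\le9B_pm^{1/s}\lambda+m\|\gamma_i\|_{L_p(\nu)}. \tag{12}$$

**Step 3: the $\gamma_i$ are small on average.** Fix $(x,h)$ and abbreviate $b(\varepsilon)=b(x,h;x+\varepsilon)$. This function does not depend on $i$, because all $K$ chains use the same couplings. Hölder's inequality and the first inequality of (10), with exponent $p'$, give
$$\sum_i|\gamma_i|^2=\mathbb E_\varepsilon\Big\langle b(\varepsilon),\sum_i\varepsilon_i\gamma_i\Big\rangle\le\big(\mathbb E_\varepsilon|b(\varepsilon)|^p\big)^{1/p}\,B_p\Big(\sum_i|\gamma_i|^2\Big)^{1/2}.$$
Comparing the $\ell_p$ and $\ell_2$ norms on $\mathbb R^K$, we obtain
$$\Big(\frac1K\sum_i|\gamma_i|^p\Big)^{1/p}\le K^{-1/q}\Big(\sum_i|\gamma_i|^2\Big)^{1/2}\le B_pK^{-1/q}\big(\mathbb E_\varepsilon|b(\varepsilon)|^p\big)^{1/p}.$$
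Take $L_p(\nu)$ norms and use (11):
$$\Big(\frac1K\sum_i\|\gamma_i\|_{L_p(\nu)}^p\Big)^{1/p}\le B_pK^{-1/q}\lambda.$$

Finally, take the $L_p$ norm of (12) over a uniform index $i$. Since $K\ge m^{q(1-1/s)}$, we have $mK^{-1/q}\le m^{1/s}$. This proves (T) with $C=10B_p$, and completes the proof of Theorem 2. ∎

## 6. Sharpness and what remains open

For $1<p\le2$, our estimate for these particular spaces is sharp up to constants. Their nonzero distances lie in $[1,N]$, so (1) and (7) give
$$c_{\mathcal P_p(\mathbb R^3)}(X,d^\alpha)\asymp_pN^{\alpha-1/p}.$$

We have not determined the worst-case distortion over all $n$-point spaces. For nonnegatively curved targets it now lies between constant multiples of $(\log n/\log\log n)^{3/4}$ and $\log n$.

Theorem 2 rules out the route to the metric cotype dichotomy problem proposed in [ANN], because for $\alpha=1$ the exponent stays above $1/2$ as $p\to1$. It does not decide that problem.
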